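\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcounter{alphathm}
\renewcommand{\thealphathm}{\Alph{alphathm}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{alphatheorem}[alphathm]{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
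\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Does a CAT(0) group with infinite Out split?]{Does a CAT(0) group with infinitely many outer automorphisms split?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite non-positively curved 2--complex whose fundamental group has Kazhdan's property (T), has infinite outer automorphism group, and is neither Hopfian nor co-Hopfian. No finite index subgroup of this group splits, over $\ZZ$ or over any other subgroup. This gives a strong negative answer to a question of Swarup. In dimension $2k$ we arrange that the outer automorphism group contains a finite index subgroup of $\GL_k(\ZZ)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group \emph{splits} if it acts on a simplicial tree without inversions and without a global fixed point. Splittings produce automorphisms. If $G = A \ast_C B$ and $z \in A$ centralizes $C$, then there is an automorphism of $G$, called a \emph{Dehn twist}, that is the identity on $A$ and conjugation by $z$ on $B$. There is a similar construction for HNN-extensions.

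Clay~\cite{Clay} determined when a right-angled Artin group $A(\Gamma)$ splits over $\ZZ$. If $\Gamma$ has three or more vertices, this happens exactly when $\Gamma$ is disconnected or has a cut vertex. He also obtained a JSJ--decomposition of a 1--ended $A(\Gamma)$ from the blocks of $\Gamma$. The criterion has since been extended to abelian edge groups~\cite{GH} and to finite index subgroups~\cite{BGT}.

A main reason for finding all splittings of a group is the expectation that they account for its automorphisms and endomorphisms. This is true for torsion-free hyperbolic groups. A non-cyclic such group that does not split over a trivial or cyclic subgroup has finite outer automorphism group~\cite{Paulin,BF} and is co-Hopfian~\cite{RS}, and Sela used splittings to prove that every such group is Hopfian~\cite{Sela}. (A group is \emph{Hopfian} if its surjective endomorphisms are injective, and \emph{co-Hopfian} if its injective endomorphisms are surjective.) For right-angled Artin groups the cyclic splittings do not suffice, as $\ZZ^3$ and $F_2 \times F_2$ show. Still, transvections and partial conjugations generate a finite index subgroup of the automorphism group~\cite{Laurence}, and they all come from splittings visible in the graph.

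Swarup asked whether this picture extends to CAT(0) groups, and in particular whether a CAT(0) group with infinite outer automorphism group has a Dehn twist of infinite order~\cite[Question~2.1]{Bestvina}. Automorphisms are known to force splittings for torsion-free groups that are hyperbolic relative to abelian subgroups~\cite{Groves} and for special groups~\cite{Fio1}.

\begin{remark}\label{rem:cheap}
Taken literally, the question has cheap counterexamples. If $\omega$ is a primitive cube root of unity, the crystallographic group $\ZZ[\omega]^2 \rtimes \la \omega \ra$ has infinite outer automorphism group and does not split. But its finite index subgroup $\ZZ^4$ splits. The real question is whether infinitely many outer automorphisms force \emph{some finite index subgroup} to split, over \emph{some} subgroup.
\end{remark}

Our first theorem shows that they do not, already in dimension two. The other two rigidity properties of hyperbolic groups fail for the same group.

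\begin{alphatheorem}[Automorphisms without splittings]\label{thmA}
There is a finite, non-positively curved, piecewise Euclidean $2$--complex whose fundamental group $G$ has Kazhdan's property \textup{(T)} and is such that:
\begin{enumerate}
\item $\Out(G)$ contains an element of infinite order,
\item $G$ is not co-Hopfian, and
\item $G$ is not Hopfian.
\end{enumerate}
\end{alphatheorem}

The group $G$ is a torsion-free CAT(0) group. Property (T) passes to finite index subgroups and rules out splittings~\cite{Watatani}, so no finite index subgroup of $G$ splits. In higher dimensions the outer automorphism group can be much larger.

\begin{alphatheorem}[Linear groups of outer automorphisms]\label{thmB}
For every $k \geq 2$ there is a finite, non-positively curved, piecewise Euclidean complex of dimension $2k$ whose fundamental group $G$ has property \textup{(T)} and is such that $\Out(G)$ contains a finite index subgroup of $\GL_k(\ZZ)$.
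\end{alphatheorem}

Every right-angled Artin group embeds in some $\GL_k(\ZZ)$~\cite{DavisJ} and in each of its own finite index subgroups. Hence every right-angled Artin group is a group of outer automorphisms of a CAT(0) group with property (T).

The idea is as follows. Take several lines in a flat, and attach to each line a finite group that commutes with the translations along it. Sliding one line parallel to itself is a Dehn twist over $\ZZ$, much like the twist at a cut vertex of a right-angled Artin group. Now two crossing lines can always be moved to their new positions by a single translation, although three lines cannot. So the twist is inner on every \emph{pair} of the finite groups, and it survives any relations that involve just two of them. Such relations are enough to force property (T), and the angles between the lines leave room to impose them without losing non-positive curvature. The groups are built in Section~\ref{sec:build}, and both theorems are proved in Section~\ref{sec:endo}.

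\begin{remark}\label{rem:earlier}
Kazhdan groups that have infinite outer automorphism group, or are not Hopfian, were constructed by Ollivier--Wise~\cite{OW}, Cornulier~\cite{Cornulier} and Belegradek--Osin~\cite{BO}, using Rips constructions or arithmetic groups with a unipotent radical. We know of no earlier example that is CAT(0). Fioravanti~\cite{Fio2} showed that abelian subgroups of special groups can give rise to automorphisms that are not virtually products of Dehn twists. Our twist is a relative of these, but special groups always split. The fibre groups of Italiano--Martelli--Migliorini~\cite{IMM} have infinite outer automorphism group and contain no $\ZZ^2$, but they can be chosen inside special groups~\cite{GM}, and then they split too.

We borrow three techniques. Property (T) comes from the method of angles between finite subgroups~\cite{DJ,EJ}. Relations are imposed by coning off graphs of large girth, as in graphical small cancellation theory~\cite{OW}. Dilating a flat to obtain a non-Hopfian group is an idea of Wise~\cite{Wise}.

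As our groups have property (T), they are not cubulated. We do not settle the question of Remark~\ref{rem:cheap} for groups acting geometrically on CAT(0) cube complexes.
\end{remark}

\section{CAT(0) groups that do not split}\label{sec:build}

In this section we associate a non-positively curved complex to an arrangement of affine subspaces. We begin with the finite groups that supply the relations. We then define the complex, and lastly we check its curvature.

\subsection*{Property (T) from finite subgroups}

\begin{definition}
Subgroups $X, X'$ of a group are \emph{$\varepsilon$--orthogonal} if, in every unitary representation of $\la X, X' \ra$ without non-zero invariant vectors, we have $|\la v,v' \ra| \leq \varepsilon$ for all unit vectors $v$ fixed by $X$ and $v'$ fixed by $X'$.
\end{definition}

We use the following sharpening of a criterion of Dymara--Januszkiewicz~\cite{DJ}.

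\begin{theorem}[{Ershov--Jaikin-Zapirain~\cite[Theorem~1.2]{EJ}}]\label{thm:EJ}
Suppose a group is generated by $n \geq 2$ finite subgroups that are pairwise $\varepsilon$--orthogonal for some $\varepsilon < 1/(n-1)$. Then the group has property \textup{(T)}.
\end{theorem}

The inductive step in the next proof follows the treatment of nilpotent groups in~\cite{EJ,EJK}.

\begin{lemma}\label{lem:finite}
Given $n \geq 2$, $c \geq 1$ and $\varepsilon > 0$, there are a prime $p$, a finite group $F$, elements $f_1,\ldots,f_n \in F$ of order $p$ and a central involution $\zeta \in F$ such that for all $i \neq j$:
\begin{enumerate}
\item $\zeta \in \la f_i, f_j \ra$,\label{f:zeta}
\item no product of between $1$ and $c$ non-trivial elements, taken alternately from $\la f_i \ra$ and $\la f_j \ra$, lies in $\la \zeta \ra$, and\label{f:girth}
\item $\la f_i \ra$ and $\la f_j \ra$ are $\varepsilon$--orthogonal.\label{f:angle}
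\end{enumerate}
\end{lemma}

\begin{proof}
Let $p \geq \max\{5,n\}$ be prime. Form the free associative $\FF_p$--algebra on $\xi_1,\ldots,\xi_n$, modulo the $\xi_i^2$ and all monomials of degree greater than $c$. The units $y_i = 1 + \xi_i$ have order $p$ and generate a finite $p$--group $Q$ of nilpotency class at most $c$. Let $S = \SL_2(\FF_p)$, and let $u_1,\ldots,u_n$ generate distinct Sylow $p$--subgroups of $S$. Any two of the $u_i$ generate $S$. Set
\[ F = Q \times S, \qquad f_i = (y_i,u_i), \qquad \zeta = (1,-I). \]

As $Q$ is solvable and $S$ is perfect, the derived series of $\la f_i,f_j \ra$ ends at $1 \times S$. Hence $\la f_i,f_j \ra = \la y_i,y_j \ra \times S$, which proves \eqref{f:zeta}. A product $y_i^{a_1}y_j^{a_2}y_i^{a_3}\cdots$ with $s \leq c$ factors has coefficient $a_1 \cdots a_s$ on the monomial $\xi_i\xi_j\xi_i\cdots$ of degree $s$. This proves \eqref{f:girth}.

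For \eqref{f:angle}, consider all groups $B \times S$ where $B$ is a finite $p$--group of class at most $b$ generated by elements $y,y'$ of order dividing $p$. As above, such a group is generated by $(y,u_i)$ and $(y',u_j)$. Let $\varepsilon_b$ be the least number such that the cyclic groups generated by these two elements are always $\varepsilon_b$--orthogonal. We show that $\varepsilon_b \to 0$ as $p \to \infty$, for each fixed $b$. It suffices to consider a non-trivial irreducible representation $V$ containing unit vectors $v,v'$ fixed by the respective generators. Then $d = \dim V$ is greater than one. Therefore $d \geq (p-1)/2$, since this bound holds for the non-trivial irreducible representations of $S$, and those of $B$ have dimension a power of $p$.

Suppose $b = 0$, so that $V$ is a representation of $S$ with character $\chi$. Let $\Pi_0,\ldots,\Pi_p$ be the orthogonal projections onto the fixed spaces of the Sylow $p$--subgroups, numbered so that $\Pi_0 v = v$ and $\Pi_1 v' = v'$, and let $e$ be their common rank. By Schur's lemma $\sum_a \Pi_a$ is the scalar $(p+1)e/d$. Each Sylow $p$--subgroup permutes the other $p$ transitively, so $\|\Pi_a v\|$ is the same for all $a \neq 0$. Hence
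\[ |\la v,v' \ra|^2 \leq \|\Pi_1 v\|^2 \leq \frac{p+1}{p} \cdot \frac{e}{d}. \]
An element $u$ of order $p$ has centralizer of order $2p$, so $|\chi(u)|^2 \leq 2p$. Averaging $\chi$ over a Sylow $p$--subgroup gives $e \leq d/p + \sqrt{2p}$. Thus $\varepsilon_0 \to 0$.

Suppose $b > 0$. The center of $B$ acts on $V$ by scalars. So the operators on $V$ of trace zero, with the Hilbert--Schmidt inner product, form a representation of $(B/Z(B)) \times S$. It has no non-zero invariant vector. If $P_v$ denotes the orthogonal projection onto the span of $v$, then
\[ |\la v,v' \ra|^2 = \tfrac1d + \la P_v - \tfrac1d I,\, P_{v'} - \tfrac1d I \ra \leq \tfrac{2}{p-1} + \varepsilon_{b-1}. \]
By induction $\varepsilon_b \to 0$. Now choose $p$ so large that $\varepsilon_c \leq \varepsilon$.
\end{proof}

\subsection*{The complex of an arrangement}

Let $\EE = \RR^{2k}$, with $k \geq 1$, and let $\Lambda \subset \EE$ be a lattice. We write $r_q$ for the point reflection $v \mapsto 2q - v$, and we identify a vector with the translation it defines. Let
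\[ W = \{\, v \mapsto \pm v + t \mid t \in 2\Lambda \,\}. \]
This group consists of the translations in $2\Lambda$ and the reflections $r_q$ with $q \in \Lambda$.

\begin{definition}\label{def:arr}
An \emph{arrangement} is a family $L_1,\ldots,L_n$ of $k$--dimensional affine subspaces of $\EE$, rational with respect to $\Lambda$, such that:
\begin{enumerate}
\item for $i \neq j$, the intersection $L_i \cap L_j$ is a single point $q_{ij}$, and
\item the origin is one of the $q_{ij}$, and those $q_{ij}$ that lie in $\Lambda$ generate $\Lambda$.
\end{enumerate}
\end{definition}

The second condition implies that $W$ is generated by the $r_{q_{ij}}$ with $q_{ij} \in \Lambda$.

\begin{example}\label{ex:five}
Let $k = 1$ and $\Lambda = \{ (x,y) \in \ZZ^2 \mid x + y \in 4\ZZ \}$. Consider the lines
\begin{gather*}
L_1 \colon y = 0, \qquad L_2 \colon x = 0, \qquad L_3 \colon x + y = 4, \\
L_4 \colon y = 3x, \qquad L_5 \colon x + 3y = 1.
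\end{gather*}
The first four meet in the points $(0,0)$, $(4,0)$, $(0,4)$ and $(1,3)$, which generate $\Lambda$. The line $L_5$ misses $\Lambda$, because $x + 3y$ is even on $\Lambda$. This arrangement will give the group of Theorem~\ref{thmA}.
\end{example}

Fix an arrangement. Let $U_i$ be the linear subspace parallel to $L_i$. Choose $0 < \theta \leq \pi/3$ so that non-zero vectors of $U_i$ and $U_j$ make an angle of at least $\theta$ whenever $i \neq j$. Apply Lemma~\ref{lem:finite} with $c \geq 2\pi/\theta$ and $\varepsilon = 1/n$.

Let $D_i = \Stab_W(L_i)$, which acts cocompactly on $L_i$, and let $X_i = \la x_i \ra$ be cyclic of order $p$. Amalgamating $W$ with each $D_i \times X_i$ along $D_i$ gives
\[ G_0 = \la\, W, X_1,\ldots,X_n \mid [D_i,X_i] = 1 \text{ for all } i \,\ra. \]
If $L = wL_i$ with $w \in W$, we put $x(L) = wx_iw^{-1}$. This depends only on $L$.

Let $P$ be the tree with $p$ edges of length one meeting at a central vertex, and let $X_i$ permute these edges cyclically. We form a tree of spaces $Z$ for the above decomposition of $G_0$. It consists of copies of $\EE$ indexed by $G_0/W$, called \emph{flats}, and copies of $L_i \times P$ indexed by $G_0/(D_i \times X_i)$, called \emph{books of type $i$}. We glue $L_i \times \{\text{a leaf}\}$ to $L_i \subset \EE$, and extend equivariantly. These gluings are along closed convex subsets, so $Z$ is CAT(0)~\cite[Chapter~II.11]{BH}. The action of $G_0$ on $Z$ is proper and cocompact, and distinct flats are disjoint. In a book, we call $L_i \times \{\text{center}\}$ the \emph{spine}, and a segment $\{\text{point}\} \times \text{edge}$ a \emph{leg}.

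Let $q$ be a point of a flat. Distinct $W$--translates of $L_i$ are disjoint, so $q$ lies in at most one book of each type. The link of $q$ in $Z$ is therefore a round sphere with a hemisphere attached along the unit sphere of $U_i$, for each book through $q$. (If $k = 1$, it is a circle with arcs of length $\pi$ attached at antipodal points.) The pole $\nu_i$ of this hemisphere is the direction of the leg at $q$. The hemispheres do not shorten distances between points of the round sphere, so in this link
\begin{equation}\label{eq:poles}
d(\nu_i,\nu_j) \geq \tfrac{\pi}{2} + \theta + \tfrac{\pi}{2} = \pi + \theta \qquad (i \neq j).
\end{equation}

Define $\rho \colon G_0 \to F$ by sending $x_i$ to $f_i$, the translations in $W$ to $1$, and the reflections in $W$ to $\zeta$. A point stabilizer in $G_0$ is conjugate into $W$ or some $D_i \times X_i$, and is finite, so $\rho$ is injective on it. Hence $K = \ker\rho$ acts freely on $Z$. The quotient $Y_0 = K \backslash Z$ is a finite non-positively curved complex.

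For each pair $i \neq j$, let $\sigma_{ij}$ be the union of the two legs at $q_{ij} \in \EE$ of types $i$ and $j$, and set
\[ H_{ij} = \la X_i, X_j, \Stab_W(q_{ij}) \ra, \qquad T_{ij} = H_{ij}\,\sigma_{ij}, \qquad N_{ij} = H_{ij} \cap K. \]
The group $\Stab_W(q_{ij})$ is $\la r_{q_{ij}} \ra$ if $q_{ij} \in \Lambda$ and is trivial otherwise. It lies in $D_i \cap D_j$ and fixes $\sigma_{ij}$ pointwise. Thus $T_{ij}$ is a connected graph whose edges are legs. Its vertices in flats have valence two, and its vertices in spines have valence $p$.

\begin{lemma}\label{lem:trees}
The graph $T_{ij}$ is a tree, and $gT_{ij}$ is disjoint from $T_{ij}$ unless $g \in H_{ij}$. The image of $T_{ij}$ in $Y_0$ is a copy of the finite graph $\Theta_{ij} = N_{ij} \backslash T_{ij}$, in which every embedded cycle has at least $4\pi/\theta$ edges.
\end{lemma}

\begin{proof}
By \eqref{eq:poles}, a reduced edge path in $T_{ij}$ is a local geodesic of $Z$. So $T_{ij}$ is a tree. Distinct points of $\sigma_{ij}$ lie in distinct $G_0$--orbits, because the type of a book and the distance to the nearest flat are invariant. Also, the stabilizer of each point of $\sigma_{ij}$ is contained in $H_{ij}$. It follows that $gT_{ij}$ can meet $T_{ij}$ only if $g \in H_{ij}$, and hence that $\Theta_{ij}$ embeds in $Y_0$.

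A cycle in $\Theta_{ij}$ with $2s$ edges lifts, after translating by an element of $H_{ij}$, to a reduced path from $q_{ij}$ to a point $g_1 \cdots g_s q_{ij} \in N_{ij}q_{ij}$. Here the $g_l$ are non-trivial and lie alternately in $X_i$ and $X_j$. Then $\rho(g_1 \cdots g_s) \in \la \zeta \ra$, so $s > c \geq 2\pi/\theta$ by Lemma~\ref{lem:finite}\eqref{f:girth}.
\end{proof}

The $G_0$--translates of the trees $T_{ij}$ have finitely many images in $Y_0$. Let $Y$ be the result of attaching a cone to each of these images. We give a cone the following metric. The triangle over a leg is Euclidean, with a right angle at the spine, angle $\theta/2$ at the apex, and angle $(\pi - \theta)/2$ at the flat. The complex $Y$ is finite and has dimension $2k$.

Let $N$ be the normal closure in $G_0$ of all the $N_{ij}$, and put
\[ \hG = G_0/N, \qquad G = K/N. \]
By van Kampen's theorem $G = \pi_1(Y)$. The universal cover $\tY$ is obtained from $N \backslash Z$ by attaching cones, so $\hG$ acts on it by isometries and there is an equivariant map $Z \to \tY$. The homomorphism $\rho$ descends to $\hG$, with kernel $G$. We use the same symbols for elements of $G_0$ and their images in $\hG$.

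\begin{proposition}\label{prop:T}
In $\hG$, each $\la x_i,x_j \ra$ is finite, and it contains $r_{q_{ij}}$ if $q_{ij} \in \Lambda$. The groups $\hG$ and $G$ have property \textup{(T)}.
\end{proposition}

\begin{proof}
Since $N_{ij}$ has been killed, $\rho$ is injective on the image of $H_{ij}$ in $\hG$. By Lemma~\ref{lem:finite}\eqref{f:zeta}, $\rho(H_{ij}) = \la f_i,f_j \ra$. So this image equals $\la x_i,x_j \ra$ and is isomorphic to $\la f_i,f_j \ra$. This proves the first statement. As the reflections $r_{q_{ij}}$ with $q_{ij} \in \Lambda$ generate $W$, the subgroups $X_1,\ldots,X_n$ generate $\hG$. They are pairwise $1/n$--orthogonal by Lemma~\ref{lem:finite}\eqref{f:angle}. Theorem~\ref{thm:EJ} applies to $\hG$, and $G$ has finite index in $\hG$.
\end{proof}

\subsection*{Curvature}

At a point $q$ of a flat, each cone through $q$ adds to the link an arc of length $\pi - \theta$ joining two poles. We call these arcs \emph{bridges}, and we write $\Sigma(q)$ for the resulting link in $Y$. By Lemma~\ref{lem:trees}, two poles are joined by at most one bridge. For $q \in \EE$, there is a bridge from $\nu_i$ to $\nu_j$ exactly when $q \in Wq_{ij}$.

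\begin{proposition}\label{prop:npc}
The complex $Y$ is non-positively curved. Near a point of $Y_0$ that is not in a flat, the union of $Y_0$ with any of the cones is convex in $Y$.
\end{proposition}

\begin{proof}
The link of an apex is a graph $\Theta_{ij}$ with edges of length $\theta/2$. By Lemma~\ref{lem:trees} it has no cycle shorter than $2\pi$. Near any other point outside $Y_0$, the complex is a product of a tree with an interval.

Consider a point of a book that is not in a flat. Near this point, a cone through it is isometric to the product of a piece of $P$ with a half-open interval. (At the spine this uses the right angles.) The cone is glued to $L_i \times P$ along a piece of $\{\text{point}\} \times P$, which is convex in both spaces. So $Y$ is locally CAT(0) there by the gluing theorem~\cite[Theorem~II.11.1]{BH}, which also gives the second statement.

It remains to show that $\Sigma(q)$ is CAT(1) when $q$ lies in a flat. It is obtained from a CAT(1) space, the link in $Z$, by attaching arcs at their endpoints. So it is locally CAT(1), and by~\cite[Theorem~II.5.4]{BH} we need only show that every isometrically embedded circle has length at least $2\pi$. This is known for a circle that uses no bridge. A circle that uses one bridge has length at least $(\pi - \theta) + (\pi + \theta)$, by \eqref{eq:poles}. If a circle uses exactly two bridges, they do not have the same pair of endpoints. The circle then also contains a path between distinct poles that uses no bridge, and the same bound holds. A circle that uses three or more bridges has length at least $3(\pi - \theta) \geq 2\pi$.
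\end{proof}

For a set $J$ of types of books through $q$, let $\Sigma_J \subseteq \Sigma(q)$ be the union of the round sphere, the hemispheres of the types in $J$, and all bridges between their poles.

\begin{lemma}\label{lem:convex}
A geodesic in $\Sigma(q)$ of length less than $\pi$ with endpoints in $\Sigma_J$ is contained in $\Sigma_J$.
\end{lemma}

\begin{proof}
A pole $\nu_j$ with $j \notin J$ is at distance at least $\pi/2$ from $\Sigma_J$, so the geodesic avoids it. Therefore the geodesic does not enter any bridge outside $\Sigma_J$. Its intersection with a hemisphere outside $\Sigma_J$ consists of geodesic segments of length less than $\pi$ with endpoints on the equator, and such segments lie in the equator.
\end{proof}

\begin{corollary}\label{cor:geodesic}
Let $\gamma$ be a local geodesic in $Z$. Suppose there is no point of a flat at which the two directions of $\gamma$ lie in the interiors of two hemispheres joined by a bridge. Then the image of $\gamma$ in $\tY$ is a geodesic. In particular, each $t \in 2\Lambda$ has translation length $\|t\|$ on $\tY$.
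\end{corollary}

\begin{proof}
At a point of a flat, the two directions lie in some $\Sigma_J$ that contains no bridge. They are at distance at least $\pi$ in $\Sigma_J$, and hence in $\Sigma(q)$ by Lemma~\ref{lem:convex}. At other points we use Proposition~\ref{prop:npc}. So the image is a local geodesic in the CAT(0) space $\tY$, and hence a geodesic. For the last statement, take a line in $\EE$ parallel to $t$.
\end{proof}

\section{Endomorphisms from moving the arrangement}\label{sec:endo}

All of our endomorphisms come from one construction. We move each $L_i$ to a parallel position, in such a way that every intersection point moves by an element of $2\Lambda$.

\subsection*{Moving the subspaces}

\begin{lemma}\label{lem:move}
Let $A$ be an invertible linear map of $\EE$ with $A\Lambda \subseteq \Lambda$ and $AU_i = U_i$ for all $i$. For each $i$ let $L_i'$ be an affine subspace parallel to $U_i$ and of the same dimension, and let $q_{ij}'$ be the point $L_i' \cap L_j'$. Suppose that:
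\begin{enumerate}
\item $t_{ij} = q_{ij}' - q_{ij}$ lies in $2\Lambda$ for all $i \neq j$, and
\item $L_i' = AL_i$ whenever $L_i$ meets $\Lambda$.
\end{enumerate}
Then there is an endomorphism $\phi$ of $G_0$ with
\[ \phi(w) = AwA^{-1} \quad (w \in W), \qquad \phi(x_i) = x(L_i'). \]
It agrees with conjugation by $t_{ij}$ on $H_{ij}$, and $\rho\phi = \rho$. Consequently $\phi$ induces endomorphisms of $\hG$ and of $G$.
\end{lemma}

\begin{proof}
We have $L_i' = L_i + t_{ij}$ for every $j \neq i$, so $x(L_i')$ is defined and equals $t_{ij}x_it_{ij}^{-1}$. Also $AWA^{-1} \subseteq W$. The element $x(L_i')$ commutes with $\Stab_W(L_i')$, so $\phi$ is well defined provided $AD_iA^{-1}$ stabilizes $L_i'$. If $L_i$ meets $\Lambda$, this holds because $L_i' = AL_i$. If not, then $D_i$ contains no reflection. It consists of translations along $U_i$, and so does $AD_iA^{-1}$.

On $X_i$ and $X_j$, the map $\phi$ is conjugation by $t_{ij}$. If $q_{ij} \in \Lambda$, then $q_{ij}' = Aq_{ij}$, and so $\phi(r_{q_{ij}}) = r_{q_{ij}'} = t_{ij}r_{q_{ij}}t_{ij}^{-1}$. Thus $\phi$ is conjugation by $t_{ij}$ on all of $H_{ij}$, and $\phi(N) \subseteq N$. The equality $\rho\phi = \rho$ is clear on generators.
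\end{proof}

Note that if $L_i' = AL_i$, then $\phi(x(L)) = x(AL)$ for every $W$--translate $L$ of $L_i$.

\begin{proposition}\label{prop:cohopf}
For every arrangement, the group $G$ is not co-Hopfian.
\end{proposition}

\begin{proof}
The points of $\EE$ that lie on $W$--translates of two different $L_i$ are rational and form finitely many $2\Lambda$--orbits. Choose an integer $m > 1$ with $(m-1)q \in 2\Lambda$ for every such point $q$. Let $\phi$ be given by Lemma~\ref{lem:move} with $A = mI$ and $L_i' = mL_i$.

Define a $\phi$--equivariant map $Z \to Z$ as follows. On $\EE$ it is $v \mapsto mv$. It sends the book along $L_i$ to the book along $mL_i$, multiplying by $m$ in the first factor and preserving the factor $P$. This map carries $T_{ij}$ isomorphically to $t_{ij}T_{ij}$, and $\phi$ carries $N_{ij}$ to $t_{ij}N_{ij}t_{ij}^{-1}$. So it induces a map $f \colon Y \to Y$ that takes each cone isometrically to a cone, and $f_* = \phi$ on $G$.

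In the domain of $f$, multiply all lengths in the flats and in the factors $L_i$ by $m$, leaving the legs and cones unchanged. We claim that $f$ is now a locally isometric embedding. Away from the flats this follows from Proposition~\ref{prop:npc}. Let $q \in \EE$, and let $J$ be the set of types of books through $q$. If $J$ has two or more elements, then $mq \in q + 2\Lambda$, so the bridges at $q$ and at $mq$ correspond. If not, there is no bridge at $q$. In both cases $f$ maps $\Sigma(q)$ isomorphically onto $\Sigma_J \subseteq \Sigma(mq)$. The claim now follows from Lemma~\ref{lem:convex}.

By~\cite[Proposition~II.4.14]{BH}, $\phi$ is injective on $G$, and $f$ lifts to an embedding of universal covers. If $\phi(G) = G$, then equivariance would make $f$ itself injective. But $f$ is multiplication by $m$ on the embedded torus $2\Lambda \backslash \EE \subset Y$. So $\phi(G) \neq G$.
\end{proof}

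\subsection*{Proof of Theorem~\ref{thmA}}

We use the arrangement of Example~\ref{ex:five}. Then $Y$ is a finite non-positively curved $2$--complex, and $G$ has property (T) and is not co-Hopfian, by Propositions~\ref{prop:T}, \ref{prop:npc} and~\ref{prop:cohopf}. The next two propositions complete the proof.

\begin{proposition}\label{prop:twist}
For the arrangement of Example~\ref{ex:five}, the group $\Out(G)$ contains an element of infinite order.
\end{proposition}

\begin{proof}
When $L_5$ is translated by $t$, each $q_{i5}$ moves by a rational linear function of $t$. So we may choose $t \in 2\Lambda$, not in $U_5$, such that each $q_{i5}$ moves by an element of $2\Lambda$. Apply Lemma~\ref{lem:move} with $A = I$, with $L_5' = L_5 + t$, and with the other lines unchanged. The resulting map $\alpha$ fixes $W$ and $x_1,\ldots,x_4$, and conjugates $x_5$ by $t$. It is an automorphism of $\hG$ and of $G$, with inverse given by $-t$.

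For $l \geq 0$ put $L = L_5 + lt$, and let $\delta_l > 0$ be the distance from the origin to $L$. We compute the translation length on $\tY$ of
\[ g = \alpha^l(x_5r_0) = x(L)\,r_0. \]
Consider the following path in $Z$. It runs from the origin straight to the nearest point $a$ of $L$. It then crosses the book along two legs to $x(L)a$, and runs straight to $x(L)0 = g0$. Its length is $2\delta_l + 2$.

The union of the $\la g \ra$--translates of this path is a local geodesic. Indeed, at $a$ the pole $\nu_5$ is at distance $\pi$ from a direction orthogonal to $L$, and likewise at $x(L)a$. At $g0$ the two directions are antipodal, since $r_0$ acts as $-I$. At each point of a flat, at least one of the two directions lies in the round sphere. By Corollary~\ref{cor:geodesic}, the translation length of $g$ on $\tY$ is $2\delta_l + 2$.

This tends to infinity with $l$. Let $h$ be a positive power of $x_5r_0$ that lies in $G$. Then the translation length of $\alpha^l(h)$ also tends to infinity. Inner automorphisms preserve translation lengths, so no positive power of $\alpha$ is inner on $G$.
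\end{proof}

\begin{remark}
In $G_0$, the automorphism $\alpha$ is a Dehn twist in the splitting over $D_5 \cong \ZZ$ that separates $D_5 \times X_5$ from the rest. Passing to $\hG$ destroys this splitting, and all others, but keeps the twist.
\end{remark}

\begin{proposition}\label{prop:hopf}
For the arrangement of Example~\ref{ex:five}, the group $G$ is not Hopfian.
\end{proposition}

\begin{proof}
Note that $2\Lambda$ is generated by $(8,0)$ and $(2,-2)$. Take $A = 3I$, with $L_i' = 3L_i$ for $i \leq 4$ and $L_5' = L_5$. The only line that moves is $L_3$, which becomes $x + y = 12$. For $i,j \leq 4$ we have $t_{ij} = 2q_{ij} \in 2\Lambda$. Among the remaining vectors $t_{i5}$, the only non-zero one is $t_{35} = (12,-4) \in 2\Lambda$. So Lemma~\ref{lem:move} gives an endomorphism $\phi$ of $\hG$. Since $\rho\phi = \rho$, we have $\phi^{-1}(G) = G$. It is therefore enough to show that $\phi$ is surjective and not injective on $\hG$.

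Let $L = L_4 + (2,-2)$, which is the line $y = 3x - 8$. It meets $L_1$ at $q = (8/3,0)$. The lines $3L_1 = L_1$ and $3L = L_4 + (8,0)$ meet at $(8,0) \in 2\Lambda$. Hence $\phi$ maps $\la x_1, x(L) \ra$ onto the conjugate of $\la x_1,x_4 \ra$ by the translation $(8,0)$. By Proposition~\ref{prop:T}, this conjugate is finite and contains $r_{(8,0)}$.

\medskip\noindent\emph{The map $\phi$ is not injective.} The point $q$ is not in $Wq_{14} = 2\Lambda$, so $\Sigma(q)$ has no bridge from $\nu_1$ to $\nu_4$. The $\la x_1,x(L) \ra$--translates of the two legs at $q$ of types $1$ and $4$ form a tree in $Z$, on which $x_1x(L)$ has an axis. By Corollary~\ref{cor:geodesic}, this axis maps to a geodesic in $\tY$. So $x_1x(L)$ has infinite order in $\hG$, while its image under $\phi$ has finite order.

\medskip\noindent\emph{The map $\phi$ is surjective.} Let $M = \phi(\hG)$. It contains $r_0$ and the translations in $6\Lambda$, among them $(24,0)$ and $(6,-6)$. We have just seen that it contains $r_{(8,0)}$. So it contains the translation $r_{(8,0)}r_0 = (16,0)$, and hence $(8,0)$.

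Next, $M$ contains $x(L_2)$ and $x(3L_3)$. Conjugating by products of the translations $(8,0)$ and $(6,-6)$, we see that $M$ contains $x(L')$ whenever $L'$ is a line $x = a$ with $a \in 2\ZZ$, or a line $x + y = b$ with $b \in 4 + 8\ZZ$. These are all of the $2\Lambda$--translates of $L_2$ and $L_3$. Thus for every $t \in 2\Lambda$, the group $M$ contains $t \la x_2,x_3 \ra t^{-1}$, and with it the reflection $r_{q_{23} + t}$. Products of two of these reflections give all translations in $4\Lambda$. As $4\Lambda + 6\Lambda = 2\Lambda$, we conclude that $W \subseteq M$. Each $\phi(x_i)$ is a $W$--conjugate of $x_i$, so $M = \hG$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmB}}

Write $\EE = \RR^k \times \RR^k$, and let $e_1,\ldots,e_k$ be the standard basis of $\RR^k$. Consider the $k+2$ subspaces
\[ \{y = 0\}, \qquad \{y = x\}, \qquad \{y = (i+1)x + e_i\} \quad (1 \leq i \leq k). \]
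Any two of them meet in a single point with rational coordinates. These points include the origin, the points $-\frac{1}{i+1}(e_i,0)$ and the points $-\frac{1}{i}(e_i,e_i)$, so they span $\EE$. Let $\Lambda$ be the lattice generated by all the intersection points. We obtain an arrangement. By Propositions~\ref{prop:T} and~\ref{prop:npc}, the complex $Y$ is non-positively curved and $G$ has property (T).

Let $\GL_k(\ZZ)$ act diagonally on $\RR^k \times \RR^k$. This action is faithful and preserves each $U_i$. Let $\mathcal{A}$ be the subgroup of elements that preserve $\Lambda$ and act trivially on $\Lambda/4\Lambda$. It has finite index, since $\Lambda$ is commensurable with $\ZZ^{2k}$, and it is torsion-free by Minkowski's lemma.

For $A \in \mathcal{A}$, apply Lemma~\ref{lem:move} with $L_i' = AL_i$. This is permitted because $t_{ij} = Aq_{ij} - q_{ij} \in 4\Lambda$. The resulting endomorphism satisfies $\phi_A(w) = AwA^{-1}$ and $\phi_A(x(L)) = x(AL)$. Hence $\phi_A\phi_B = \phi_{AB}$, and we obtain a homomorphism $\mathcal{A} \to \Out(G)$.

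Suppose $\phi_A$ is inner on $G$. Then it preserves translation lengths on $\tY$. The group $G$ contains $2\Lambda$, on which $\phi_A$ acts as $A$. By Corollary~\ref{cor:geodesic}, $\|At\| = \|t\|$ for all $t \in 2\Lambda$. So $A$ is an isometry preserving a lattice, and it has finite order. Therefore $A = I$, and $\mathcal{A}$ embeds in $\Out(G)$. \qed

\end{document}
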